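\documentclass[a4paper,british,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,hyperref,lmodern,babel}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Sen's conjecture for all simple gauge groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $L^2$ harmonic forms on the reduced moduli spaces of monopoles on $\R^3$ with maximal symmetry breaking, for every compact simple group and every charge. As predicted by S-duality, they are indexed by a positive root and a pair of coprime integers. The proof rests on a gluing construction which is uniform over all asymptotic regions, and on a formula for the Euler characteristic.
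\end{abstract}

\maketitle

\section*{Introduction}

This paper computes the $L^2$ harmonic forms of the moduli spaces of monopoles on $\R^3$. These are complete hyperk\"ahler manifolds. Once a flat factor is removed, the first ones are two ALF gravitational instantons: the Taub-NUT metric, a building block in the Kummer construction of Biquard and Minerbe \cite{BM}, and the Atiyah-Hitchin metric \cite{AH}, which that construction misses. In dimension four the $L^2$ harmonic forms are known \cite{HHM}, and they enter the formula of \cite{BM} for the Euler characteristic of an ALF space. In higher dimension, a monopole can break into smaller ones in many ways and at many scales. The curvature does not decay, and the expected answer comes from physics.

Let $G$ be a compact simple group of adjoint type, with maximal torus $T$. An invariant inner product identifies $\ft$ with its dual. The characters of $T$ form the root lattice $Q\subset\ft$, and the coroots are the $\alpha^\vee=2\alpha/\abs\alpha^2$. Fix a regular element $\mu\in\ft$; it determines the positive roots. A monopole is a finite energy solution of $F_A=*d_A\Phi$ on $\R^3$ such that $\Phi$ tends to the adjoint orbit of $\mu$. At a distant point $p$, the field $\Phi$ is then conjugate to $\mu-\gamma/(2\abs p)+O(\abs p^{-2})$. The magnetic charge $\gamma$ is a sum of simple coroots, and we write $\hgt\gamma$ for the number of terms.

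For $\gamma\neq0$, the moduli space of framed monopoles is a product $M_\gamma=\R^3\times N_\gamma$, and $T$ acts on it by changing the framing. The vector field $X_\mu$ generated by $\mu$ is parallel, and $N_\gamma$ is locally the product of this direction with a hyperk\"ahler manifold of dimension $4\hgt\gamma-4$, the reduced moduli space. Given an electric charge $q\in Q$, let $\cH(\gamma,q)$ be the space of complex $L^2$ forms on $N_\gamma$ which have weight $q$ under $T$, are killed by $\iota_{X_\mu}$, and are harmonic along the hyperk\"ahler factor.

Sen \cite{Sen} deduced the dimension of these spaces from S-duality when $G$ has rank one, and the prediction was extended to all groups in \cite{GL,LWY,DFHK}. In rank one, Segal and Selby \cite{SS} obtained the predicted forms from compactly supported cohomology. Hitchin \cite{Hit} proved that only the middle degree can occur, and settled the Atiyah-Hitchin and Taub-NUT cases. The coprime case \cite{FKS} and the case of charge three \cite{KR} were derived from a compactification announced in \cite{FKS}. In higher rank, the metric is explicit when no simple coroot is repeated in $\gamma$, and the predicted form has then been written down \cite{GL,LWY,Gib}. We prove the prediction in general.

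\begin{thm}\label{main}
Let $G$ be any compact simple group of adjoint type and $\mu$ any regular element. If
$$(\gamma,q)=(k\alpha^\vee,\ell\alpha)$$
for a positive root $\alpha$ and coprime integers $k\geq1$ and $\ell$, then $\cH(\gamma,q)$ has dimension one and lies in degree $2\hgt\gamma-2$. For all other charges, $\cH(\gamma,q)=0$.
\end{thm}

The main content lies in rank at least two. For instance, the highest coroot of $E_8$ gives a hyperk\"ahler manifold of dimension $112$ with exactly one $L^2$ harmonic form. To our knowledge, even existence was open when $\alpha$ is not simple and some simple coroot is repeated in $k\alpha^\vee$. The topological method of \cite{SS} cannot give it, since the harmonic form of Taub-NUT is already exact. Moreover this form sits at the bottom of the continuous spectrum and decays only polynomially, and such forms reappear at infinity in the larger moduli spaces.

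The proof has two parts. We first show that superposing monopoles which are far from each other is almost an isometry, whatever their own sizes. This is less precise than the asymptotics of \cite{Bie,KS} in the regions that they treat, but it covers every region for every group. We then show that at a large scale the Hodge-de Rham operator behaves like a sum of flat operators, one for each way of splitting $\gamma$ into charges that carry $L^2$ harmonic forms. In the Euler characteristic, only the splittings into equal charges survive. The resulting formula (Theorem \ref{euler}) determines all the dimensions by induction.

Several ideas are borrowed. The perturbation of approximate monopoles goes back to Taubes \cite{JT,Tau}. We get uniform estimates by contradiction and rescaling, as is done in \cite{BM}. The principle that infinity contributes to an index as free identical particles would is due to Yi, Sethi-Stern and Green-Gutperle \cite{Yi,SeS,GG}, in the theory of D-branes. We implement it with Witten's deformation \cite{Wit}. The torus action was used to count dyons in \cite{SY}.

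The first section builds the gluing map. The second one studies forms of small energy, and the third one counts them and proves the theorem. An appendix contains the weighted estimates on monopoles that are used throughout. Constants may depend on $G$, $\mu$ and the charges, but never on the monopole.

\section{A gluing construction}

\subsection{The moduli spaces}\label{sec:moduli}

We write the points of $\R^3$ as $p=(z,t)\in\C\times\R$. The coordinate $t$ is vertical, and the \emph{horizontal distance} is the distance between projections on $\C$. We see $(A,\Phi)$ as a connection $c=A+\Phi\,dx_0$ on $\R^4$, invariant in $x_0$, so that the equation reads $F_c^+=0$. The \emph{zero modes} are the $L^2$ solutions of $\cD_c\psi=0$, where $\cD_c=d_c^*\oplus d_c^+$. A framing is a parallel trivialisation along the positive $t$-axis in which $\Phi$ tends to $\mu$. If $a=O(\abs p^{-7/4})$, a framing of $c$ induces one of $c+a$.

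We take the following facts from the general theory; see \cite{AH} in rank one and \cite{Wei,Jar,Men} for any group.
\begin{itemize}
\item The space $M_\gamma$ is a hyperk\"ahler manifold of dimension $4\hgt\gamma$. Its tangent space is the space of zero modes, with the $L^2$ metric $g$.
\item A family of monopoles with $\dot c=O(\abs p^{-7/4})$ defines a curve in $M_\gamma$, whose velocity is the orthogonal projection of $\dot c$ on the zero modes. Every curve has a \emph{Coulomb lift}, for which $\dot c$ is a zero mode.
\item Euclidean motions lift to isometries, which rotate the K\"ahler forms. The translations $-\iota_vF_c$ and $X_\mu=d_c\Phi$ are parallel and span a quaternionic line.
\end{itemize}
The coordinate $x(m)$ on the first factor of $M_\gamma=\R^3\times N_\gamma$ is the \emph{centre}. This factor has metric $E\abs{dx}^2$, where $E=\int\abs{d_c\Phi}^2=2\pi\langle\mu,\gamma\rangle$ is the energy. We identify $N_\gamma$ with both $\{x=0\}$ and $M_\gamma/\R^3$.

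Let $\cO$ be the orbit of $\mu$. Where $\Phi$ is close to $\cO$, it reduces the bundle to $T$, and we write $c=b+w$, with $b$ a $T$-connection and $w$ in $\ft^\perp$. Choose a smooth equivariant map $\Psi:\fg\to\mathrm{Hom}(\ft,\fg)$, supported near $\cO$, such that $\Psi(\phi)$ is the inclusion for $\phi\in\ft$ near $\mu$. The Killing field $X_\xi$ generated by $\xi\in\ft$ is the projection of $d_c(\Psi(\Phi)\xi)$, so it is bounded on $M_\gamma$. By Stokes' formula, the parallel form $\kappa=\frac1{2\pi}g(X_\mu,\cdot)$ satisfies
\begin{equation}\label{kappa}
\kappa(X_\xi)=\langle\gamma,\xi\rangle .
\end{equation}

For a small constant $\epsilon_0$, the \emph{core} of a monopole $m$ is
$$Z(m)=\{\abs{F_c}\geq\epsilon_0\}\cup\{\dist(\Phi,\cO)\geq\epsilon_0\}\subset\R^3.$$
Put $r=1+\dist(\cdot,Z(m))$. By Lemma \ref{decay}, the core is non-empty and is covered by a bounded number of unit balls. Moreover, for some $\nu>0$ and for every zero mode $\psi$,
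\begin{equation}\label{bounds}
\begin{gathered}
\abs w\leq Ce^{-\nu r}\ \text{ off }Z(m),\qquad \dist(\Phi,\cO)\leq Cr^{-1},\\
\abs{\nabla^lF_c}\leq C_lr^{-2},\qquad\abs{\nabla^l\psi}\leq C_lr^{-2}\norm\psi_{L^2}.
\end{gathered}
\end{equation}
The same lemma bounds the Hausdorff distance between cores:
\begin{equation}\label{lip}
d_H(Z(m),Z(m'))\leq C(1+d(m,m')).
\end{equation}
We use the norms $\norm a_*=\sup r^{7/4}\abs a$ and $\norm f_{**}=\sup r^{11/4}\abs f$, the first of which dominates the $L^2$ norm. Lemma \ref{inverse} gives a right inverse $G_c$ of $\cD_c$, with range orthogonal to the zero modes, such that $\norm{G_cf}_*\leq C\norm f_{**}$.

\begin{lem}\label{bounded}
The manifold $M_\gamma$ is complete, with bounded curvature and positive injectivity radius.
\end{lem}

\begin{proof}
By (\ref{bounds}) and (\ref{lip}), the Coulomb lift of a curve of finite length converges for $\norm\cdot_*$. So the curve converges, by Lemma \ref{inverse}(3). The second fundamental form of the set of monopoles and the O'Neill tensor of the quotient are both obtained by applying $G_c$ to a pointwise bilinear expression in two zero modes. Hence the curvature is bounded.

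The Coulomb lift of a geodesic satisfies
\begin{equation}\label{geod}
\ddot c=-G_c\big([\dot c\wedge\dot c]^+\big).
\end{equation}
If the initial velocity $\psi$ has norm one, then $c(\tau)=c+\tau\psi+O(\tau^2)$ for $\norm\cdot_*$. Suppose that $c(\tau)=k\cdot c$ for a small $\tau>0$ and a gauge transformation $k$ preserving the framing. Then $\abs{d_ck}\leq C\tau r^{-7/4}$, so $k=\exp\xi$ with $\abs\xi\leq C\tau$ and $\xi\to0$ at infinity. This gives $\tau\psi=-d_c\xi+O(\tau^2)$. Since $d_c\xi$ is orthogonal to $\psi$, we get $\tau\leq C\tau^2$. So there are no short geodesic loops.
\end{proof}

Since $M_\gamma$ is Ricci-flat, its pointed sequences therefore subconverge smoothly.

A framed monopole $m$ has a unique representative $c(m)$ with $A_t=0$ which tends to $\mu\,dx_0$ as $t\to+\infty$ and induces the framing. We call it the \emph{axial} representative, and we put $\hat c(m)=c(m)-\mu\,dx_0$. Integrating $\partial_tc=\iota_{\partial_t}F_c$ and its derivatives on vertical lines, we find
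\begin{equation}\label{axial}
\abs{\partial^l\hat c(m)}\leq\frac{C_l}{1+\text{horizontal distance to }Z(m)}.
\end{equation}

More generally, a gauge is \emph{framed} if $A_t=O(\abs p^{-7/4})$ and if, as $t\to+\infty$, the gauge tends to the framing and $c$ tends to $\mu\,dx_0$. We shall use the following remark.

\smallskip
$(\ast)$ \emph{Let $c_n$, $c_n'$ be monopoles of bounded energy in framed gauges. Suppose that, over a union of unit discs of $\C$, the difference $c_n-c_n'$ and the $L^1$ norms of its $t$-component on vertical lines tend to zero uniformly. Then the difference of the axial representatives tends to zero uniformly there.}
\smallskip

Indeed, the axial representatives agree up to $o(1)$ and up to gauge transformations $k_n\to1$. So their difference is $dk_n+o(1)$. It tends to zero weakly, hence uniformly by (\ref{axial}).

\subsection{Clusters}

Let $m_n$ be a sequence in $M_\gamma$. After extraction, there are finitely many points $p_{a,n}\in Z(m_n)$ whose mutual distances tend to infinity, such that $Z(m_n)$ stays at bounded distance from them. By (\ref{axial}), we may assume that $c(m_n)(\cdot+p_{a,n})$ converges smoothly on compact sets. By (\ref{bounds}), the limits $c_a$ are non-trivial monopoles, which we call the \emph{clusters} of the sequence. The charge is the degree of the $T$-bundle around the core, so the charges of the clusters add up to $\gamma$.

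\begin{lem}\label{tangent}
After extraction, there are linear isometries $I_n$ from $\bigoplus_a\ker\cD_{c_a}$ onto $T_{m_n}M_\gamma$ with the following property. Near $p_{a,n}$, the Coulomb lift of the geodesic $\exp(\tau I_n\psi)$ converges, together with its velocity, to that of $\exp(\tau\psi_a)$, locally uniformly in $\tau$ and $\psi=(\psi_a)$.
\end{lem}

\begin{proof}
An orthonormal basis of zero modes subconverges near each $p_{a,n}$. By (\ref{bounds}) no $L^2$ norm is lost, so the limit is orthonormal in $\bigoplus_a\ker\cD_{c_a}$. It is a basis because the dimensions agree, and this defines $I_n$. Along geodesics of bounded length, (\ref{bounds}) holds with a fixed weight $r$ because of (\ref{lip}). So (\ref{geod}) passes to the limit, and the limit curves are geodesics with initial velocities $\psi_a$.
\end{proof}

\begin{lem}\label{close}
If $c(m_n)-c(m_n')\to0$ uniformly on $\R^3$, then $d(m_n,m_n')\to0$.
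\end{lem}

\begin{proof}
We drop the index $n$. By (\ref{axial}) the derivatives also converge, so by (\ref{bounds}) the two weights $r$ are comparable. There is a gauge transformation which makes $\Phi'$ commute with $\Phi$ away from a bounded neighbourhood of the core, and which is a smooth function of $(\Phi,\Phi')$, equal to $1$ on the diagonal. After applying it, $a=c'-c$ still tends to zero with its derivatives, and $\abs{a_t}\leq Cr^{-2}$.

The two reductions to $T$ now agree away from the core. Let $\beta$ be the $\ft$-valued form $b'-b$, cut off near the core. Both $a-\Psi(\Phi)\beta$ and $d^+\beta$ are $O(e^{-\nu r})$, and they tend to zero uniformly. Convolution with the flat fundamental solution gives a form $\beta_0$ with $d^+\beta_0=d^+\beta$ and $\norm{\beta_0}_*\to0$. The form $d(\beta-\beta_0)$ is harmonic and decays, so it vanishes. Thus
$$\beta-\beta_0=d\xi,\qquad \xi=-\int_t^\infty(\beta-\beta_0)_t,$$
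and $\xi\to0$ uniformly. The gauge transformation $\exp(\Psi(\Phi)\xi)$ preserves the framing. It changes $a$ into $\Psi(\Phi)\beta_0$ plus a term which is $O(e^{-\nu r})$ and tends to zero uniformly. Now $\norm a_*\to0$, and Lemma \ref{inverse}(3) applies.
\end{proof}

\subsection{The approximate monopole}

Let $\lambda=(\gamma_1,\dots,\gamma_s)$ be a decomposition of $\gamma$ into non-zero charges. Let $\Omega_\lambda(S)\subset\prod M_{\gamma_j}$ be the set of $y=(y_j)$ whose cores are at mutual horizontal distances larger than $S$. The sizes of the cores are not restricted. For sequences $m_n\in M_\gamma$ and $y_n\in\Omega_\lambda(S_n)$ with $S_n\to\infty$, we write
$$m_n\sim y_n\quad\text{if}\quad\hat c(m_n)-\sum_j\hat c(y_{n,j})\to0\ \text{ uniformly on }\R^3.$$
By (\ref{bounds}) and (\ref{axial}), $Z(m_n)$ is then at bounded Hausdorff distance from $\bigcup_jZ(y_{n,j})$, and the clusters of $m_n$ are those of all the $y_{n,j}$. After extraction, Lemma \ref{tangent} gives linear isometries $\Lambda_n$ from the tangent space at $y_n$ to the tangent space at $m_n$.

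Here is an example. Suppose that the horizontal distances between the $p_{a,n}$ tend to infinity. Since $\abs{\partial_tc}\leq Cr^{-2}$, the convergence to $c_a$ is then uniform on vertical cylinders, and $c_a$ is an axial representative. Hence
\begin{equation}\label{generic}
m_n\sim\big(c_a(\cdot-p_{a,n})\big)_a .
\end{equation}
With a single cluster, this and Lemma \ref{close} show that the subsets of $N_\gamma$ on which $\diam Z$ is bounded are relatively compact.

\begin{lem}\label{superpose}
Let $y_n\in\Omega_\lambda(S_n)$ with $S_n\to\infty$. Then there is a sequence $m_n\sim y_n$. For any such sequence and any bounded tangent vectors $\psi_n$ at $y_n$, we have $\exp(\Lambda_n\psi_n)\sim\exp(\psi_n)$.
\end{lem}

\begin{proof}
Choose a smooth map $k:\fg\to G$ with $k(\mu)=1$, such that $k(\phi)$ conjugates $\phi$ into $\ft$ when $\phi$ is near $\mu$. We drop $n$ and put $c_j=k(\Phi_j)\cdot c(y_j)$, which is in a framed gauge. Let $r_j$ be the weight of $y_j$, and let $\delta_j$ be the horizontal distance to $Z(y_j)$. Where $\delta_j\geq S/6$, we have
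$$c_j=\mu\,dx_0+b_j+w_j,\qquad b_j\in\ft,\quad w_j\in\ft^\perp.$$
There $b_j$ is $O(1/S)$. Its $t$-component and $db_j$ are $O(r_j^{-2})$, while $w_j$ and $d^+b_j$ are $O(e^{-\nu r_j})$.

Let $\chi_j(z)$ be a cut-off function, equal to $1$ for $\delta_j\leq S/6$ and to $0$ for $\delta_j\geq S/4$. Define
$$c=c_j-(1-\chi_j)w_j+\Psi(\Phi_j)\sum_{j'\neq j}b_{j'}\quad\text{where }\delta_j\leq S/3,$$
and $c=\mu\,dx_0+\sum b_j$ elsewhere. The formulas agree where $S/4\leq\delta_j\leq S/3$. The values of $\Psi(\Phi_j)$ commute with each other, and $d_{c_j}\Psi(\Phi_j)=O(e^{-\nu r_j})$. So $F_c^+$ is $O(e^{-\nu r})$, where $r=\min r_j$, and it tends to zero uniformly. Therefore $\norm{F_c^+}_{**}\to0$. Lemma \ref{inverse}(2) gives a monopole $m=c+a$ with $\norm a_*\to0$.

For each $j$, apply $(\ast)$ to $c+a$ and $c_j$ over the set where $\delta_{j'}>S/3$ for all $j'\neq j$. The other $\hat c(y_{j'})$ tend to zero there, and these sets cover $\C$. This proves that $m\sim y$.

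For the last assertion, let $a$ and $a_j$ be the increments of $c(m)$ and $c(y_j)$ along the Coulomb lifts of the geodesics. They are $O(r^{-2})$ and $O(r_j^{-2})$, and $a-\sum a_j\to0$ uniformly by Lemma \ref{tangent}. So $(\ast)$ applies again over the same sets.
\end{proof}

\subsection{The gluing map}

A centre of mass construction turns this relation into a smooth map.

\begin{thm}\label{glue}
For $S_0$ large, there is a smooth map $\Gamma:\Omega_\lambda(S_0)\to M_\gamma$ which does not depend on the ordering of the factors, and which commutes with translations, with rotations about the vertical axis and with $T$. It has the following properties.
\begin{enumerate}
\item If $y_n\in\Omega_\lambda(S_n)$ with $S_n\to\infty$, then $\Gamma(y_n)\sim y_n$ and $d\Gamma-\Lambda_n\to0$ at $y_n$. In particular, $\Gamma^*g-g\to0$ uniformly on $\Omega_\lambda(S)$ as $S\to\infty$.
\item The core of $\Gamma(y)$ splits into parts at bounded Hausdorff distance from the $Z(y_j)$. The point $y$ is determined by $\Gamma(y)$ and this splitting.
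\item Let $m\in M_\gamma$. Every splitting of $Z(m)$ into parts at large enough mutual horizontal distances arises in this way, for some $\lambda$.
\end{enumerate}
\end{thm}

\begin{proof}
Consider the set of those $m$ which minimise $\sup\abs{\hat c(m)-\sum\hat c(y_j)}$. By Lemmas \ref{superpose} and \ref{close}, the minimum and the diameter of this set tend to zero as $S\to\infty$. Let $\Gamma_0(y)$ be its circumcentre. This is a Borel map with the required symmetries. The same lemmas show that, along a sequence,
\begin{equation}\label{expmap}
d\big(\Gamma_0(\exp\psi_n),\exp(\Lambda_n\psi_n)\big)\to0.
\end{equation}
By Lemma \ref{bounded}, $\Gamma_0$ therefore converges to a local isometry between the pointed limits of the two manifolds.

Fix a smooth radial probability measure supported in a small ball of the tangent space, and push it forward by $\Gamma_0\circ\exp_y$. We define $\Gamma(y)$ as the Riemannian centre of mass \cite{Kar} of the result. This operation respects the symmetries, turns uniform convergence into smooth convergence, and leaves a local isometry unchanged. So $\Gamma$ converges smoothly to the same local isometry, and (\ref{expmap}) gives (1). We also see that $\Gamma$ is injective on balls of a fixed radius, when $S_0$ is large.

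Suppose that $\Gamma(y_n)=\Gamma(y_n')$ with the same splitting, and that $S_n\to\infty$. By (\ref{axial}), $c(y_{n,j})-c(y'_{n,j})\to0$ uniformly. Then $d(y_n,y_n')\to0$, so $y_n=y_n'$ for large $n$. This proves (2).

For (3), consider a sequence $m_n$ whose cores split into parts at horizontal distances at least $S_n\to\infty$. Apply Lemma \ref{tangent}, taking for the $\psi_a$ horizontal translations with distinct velocities. If $\tau_n\to\infty$ slowly enough, then $\tau_n=o(S_n)$ and the clusters of $m_n'=\exp(\tau_nI_n\psi)$ are at diverging horizontal distances. So (\ref{generic}) holds for $m_n'$. Superposing the clusters within each part, we obtain $y_n'$ with $m_n'\sim y_n'$, and $d(m_n',\Gamma(y_n'))\to0$ by Lemma \ref{close}. Thus a path of length $o(S_n)$ joins $\Gamma(y_n')$ to $m_n$. By (1), (\ref{lip}) and completeness, this path lifts through $\Gamma$.
\end{proof}

\subsection{The radius}

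Let $E_j$ be the energy in charge $\gamma_j$. The quotient of $\prod M_{\gamma_j}$ by simultaneous translations is
$$Y_\lambda=W_\lambda\times N_\lambda,\qquad W_\lambda=(\R^3)^s/\R^3,\qquad N_\lambda=\prod N_{\gamma_j}.$$
The norm of $W_\lambda$ is given by $2E\abs x^2=\sum_{j,j'}E_jE_{j'}\abs{x_j-x_{j'}}^2$. From now on, we also regard $\Gamma$ as a map from an open subset of $Y_\lambda$ to $N_\gamma$.

\begin{lem}\label{radius}
There is a smooth function $\rho\geq1$ on $N_\gamma$, invariant under rotations and under $T$, with the following properties.
\begin{enumerate}
\item It is proper and comparable to $1+\diam Z$, and the core lies within distance $C\rho$ of the centre.
\item At infinity, $\abs{d\rho}\to1$ and $\abs{\nabla^2\rho}\to0$.
\item Let $y_n\in\Omega_\lambda(S_n)$, with $S_n\to\infty$, have centres $x_n\in W_\lambda$. If $\rho(y_{n,j})=o(\abs{x_n})$ for all $j$, then $\rho(\Gamma(y_n))/\abs{x_n}\to1$ and $\Gamma^*d\rho-d\abs x\to0$ at $y_n$.
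\end{enumerate}
\end{lem}

\begin{proof}
Let $e=\abs{d_c\Phi}^2$ be the energy density. The variation of $\langle F\wedge F\rangle$ along a zero mode $\psi$ is $2d\langle\psi\wedge F\rangle$. So for a bounded Lipschitz function $\zeta$,
\begin{equation}\label{transgression}
\frac d{d\tau}\int\zeta\,e=-\int\langle\iota_{\nabla\zeta}F,\psi\rangle .
\end{equation}
If $\nabla\zeta$ is replaced by a constant vector $v$, the right-hand side becomes $E\,v\cdot dx(\psi)$.

Choose a smooth non-decreasing function $\varphi$ on $\R_+$ which is the identity on $[0,1]$ and is constant near infinity. Let $\epsilon_1>0$ be smaller than the squared energy of every non-trivial monopole. We define a $C^1$ function $R(m)>0$ by
\begin{equation}\label{defR}
\iint\varphi\big(\abs{p-p'}^2/R^2\big)\,e(p)e(p')\,dp\,dp'=\epsilon_1 .
\end{equation}

Consider a sequence with at least two clusters. Then $R\to\infty$, and the left-hand side is $\sum E_aE_{a'}\varphi(\abs{p_a-p_{a'}}^2/R^2)+o(1)$. By the choice of $\epsilon_1$, all the arguments of $\varphi$ here are at most $\frac12+o(1)$. So $\rho_0=R\sqrt{\epsilon_1/2E}$ is asymptotic to the norm of the configuration $(p_{a,n})_a$. We may assume that the direction of this configuration tends to a unit vector $v=(v_a)$, normalised by $\sum E_av_a=0$. Differentiating (\ref{defR}) with the help of (\ref{transgression}), and using dominated convergence, we get
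\begin{equation}\label{drho}
d\rho_0(I_n\psi)\to\sum_aE_a\,v_a\cdot dx(\psi_a).
\end{equation}

By Lemma \ref{tangent}, the right-hand side is constant along the limit geodesics. So on the pointed limit, $\rho_0-\rho_0(m_n)$ tends to a function with parallel gradient of norm one. Define $\rho-1$ as the average of $\rho_0\circ\exp_m$ for the radial measure used above. This average preserves affine functions and makes the convergence smooth. So (2) holds, and $\rho$ still satisfies (\ref{drho}).

The first half of (1) is now clear. For the second half, follow $-\nabla\rho$ for a length $O(\rho)$ to reach a fixed compact set, and use (\ref{lip}). In (3), $v_a$ depends only on the factor $y_{n,j}$ to which the cluster belongs. The sum of the $E_a\,dx(\psi_a)$ over the clusters of this factor is the limit of $E_j\,dx_j$. So (3) follows from (\ref{drho}) and Theorem \ref{glue}(1).
\end{proof}

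Let $\Omega^\sharp_\lambda\subset Y_\lambda$ be the set where the horizontal distances between the centres exceed a large constant times $\sum\rho(y_j)$. Let $\fS_\lambda$ be the group of permutations of the factors with equal charges. A set has at most one splitting into $s$ parts whose diameters are all smaller than their mutual distances. So, by Theorem \ref{glue}(2), $\Gamma$ embeds $\Omega_\lambda^\sharp/\fS_\lambda$ in $N_\gamma$.

\subsection{The phase}

Let $X_{\rm rot}$ be the Killing field on $M_\gamma$ induced by the rotation field $\zeta$ about the vertical axis. We claim that
\begin{equation}\label{rot}
\abs{X_{\rm rot}}\leq C\rho\ \text{ on }N_\gamma,\qquad\kappa(X_{\rm rot})=\pm\tfrac12\abs\gamma^2,
\end{equation}
with a universal sign. Let $\vartheta$ be the angle from the positive $t$-axis, and let $\chi$ be a cut-off function which vanishes for $\abs p\leq C\rho$ and equals $1$ for $\abs p\geq2C\rho$. Then $X_{\rm rot}$ is the projection of
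$$-\iota_\zeta F\pm d_c\big(\tfrac12\chi\,(1-\cos\vartheta)\,\Psi(\Phi)\gamma\big).$$
Indeed the second term does not move the framing, and by (\ref{multipole}) it cancels the leading part of the first term. The sum is $O(\rho\abs p^{-2})$ for $\abs p\geq2C\rho$, and its $L^2$ norm is $O(\rho)$. As $F$ is anti-self-dual, $\iota_\zeta F$ is pointwise orthogonal to $d_c\Phi$. Stokes' formula for the second term then gives the value of $\kappa$.

The closed form $\sigma=\Gamma^*\kappa-\sum\kappa_j$ descends to $\Omega_\lambda^\sharp/\fS_\lambda$. Since $\Gamma$ preserves $X_\mu$, Theorem \ref{glue}(1) shows that $\sigma\to0$ uniformly as the separation tends to infinity.

\begin{lem}\label{periods}
The periods of $\sigma$ vanish on loops of $\Omega_\lambda^\sharp$ along which the centres are fixed. All its periods on $\Omega_\lambda^\sharp/\fS_\lambda$ are integer combinations of the numbers $2\pi\langle\gamma_j,\gamma_{j'}\rangle$ and $\pi\abs{\gamma_j}^2$.
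\end{lem}

\begin{proof}
For the first assertion, dilate the configuration of centres. The period and the length of the loop do not change, while $\sigma\to0$.

The space $\Omega_\lambda^\sharp$ is equivariantly homotopy equivalent to the product of $N_\lambda$ with the configuration space of $s$ points in $\C$. So the first homology of the quotient is generated by the loops above and by elementary braids. In such a braid, a pair $(y_j,y_{j'})$ is rotated about the vertical axis, and the other monopoles stay fixed as far away as we wish. The angle of rotation is either $2\pi$, or $\pi$ if this rotation exchanges $y_j$ and $y_{j'}$.

By Lemma \ref{close}, when the separations are large, the image of the loop under $\Gamma$ is uniformly close to the loop obtained by gluing the pair first. So these two loops are homotopic. Sending the other monopoles to infinity, we are reduced to $s=2$. Then the equivariance of $\Gamma$ and (\ref{rot}) show that $\sigma$ takes the constant value
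$$\pm\tfrac12\big(\abs{\gamma_j+\gamma_{j'}}^2-\abs{\gamma_j}^2-\abs{\gamma_{j'}}^2\big)=\pm\langle\gamma_j,\gamma_{j'}\rangle$$
on the generator of the rotations.
\end{proof}

\section{Forms of small energy}

\subsection{The twisted operator}

Fix $\theta\in\R$. From now on, $d$ acting on forms on $N_\gamma$ denotes the flat unitary differential $d-i\theta\kappa$. On products we use $\sum\kappa_j$ in place of $\kappa$. Norms are $L^2$ norms. We put $D=d+d^*$, and we let $\cH_\gamma$ be the $L^2$ kernel of $D$ on $N_\gamma$. For a $T$-invariant function $f$ with bounded gradient, we put $d_f=e^{-f}de^f$ and $D_f=d_f+d_f^*$. By completeness these operators $D$ and $D_f$ are essentially self-adjoint on compactly supported forms, and $\norm{D_fu}^2=\norm{d_fu}^2+\norm{d_f^*u}^2$.

On forms of weight $q$, Cartan's formula and (\ref{kappa}) give
$$d_f\iota_{X_\xi}+\iota_{X_\xi}d_f=i\langle q-\theta\gamma,\xi\rangle .$$
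The fields $X_\xi$ are bounded and $Q$ is discrete, so
\begin{equation}\label{weights}
\norm u\leq C\norm{D_fu}\quad\text{if $u$ has weight }q\neq\theta\gamma,
\end{equation}
with $C$ independent of $q$ and $f$.

For $\theta=\langle q,\mu\rangle/\langle\gamma,\mu\rangle$, the forms of weight $q$ are parallel along $X_\mu$ for the twisted connection, so $\cH(\gamma,q)\subset\cH_\gamma$. Hence $\cH(\gamma,q)=0$ unless $q$ is proportional to $\gamma$. Since $\kappa$ is parallel, we also have, for every $\theta$,
\begin{equation}\label{split}
\cH_\gamma=\cH(\gamma,\theta\gamma)\oplus\big(\kappa\wedge\cH(\gamma,\theta\gamma)\big),
\end{equation}
where both terms are zero if $\theta\gamma\notin Q$. We put $h(\gamma)=\dim\cH(\gamma,\theta\gamma)$.

The next lemma is the argument of Gromov and Jost-Zuo, as used in \cite{Hit}.

\begin{lem}\label{middle}
The space $\cH(\gamma,\theta\gamma)$ lies in degree $2\hgt\gamma-2$.
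\end{lem}

\begin{proof}
Two of the K\"ahler forms satisfy $\omega_2=d\iota_{X_{\rm rot}}\omega_1$, and their restrictions to $N_\gamma$ are K\"ahler forms of the hyperk\"ahler factor. For $u\in\cH_\gamma$, the form $\omega_2\wedge u$ is harmonic. By (\ref{rot}), it is the $L^2$ limit of $d(\chi(\rho/R)\,\iota_{X_{\rm rot}}\omega_1\wedge u)$ as $R\to\infty$, where $\chi$ is a cut-off function. So it vanishes. Thus the Lefschetz operator, its adjoint and their commutator all vanish on $\cH_\gamma$.
\end{proof}

Let $A(L,R)\subset N_\gamma$ be the set of monopoles whose core contains two points at a distance between $L$ and $R$. We shall prove the following two statements together, by induction on $\hgt\gamma$.

\begin{enumerate}
\item[(H)] \emph{We have $h(\gamma)=1$ if $(\gamma,\theta\gamma)=(k\alpha^\vee,\ell\alpha)$ with $k$ and $\ell$ coprime, and $h(\gamma)=0$ otherwise.}
\item[(N)] \emph{For every $\epsilon>0$ there are $L$ and $C$ such that, for all $R\geq1$ and all $u$,}
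$$\norm u_{A(L,R)}\leq\epsilon\norm u+CR\norm{Du}.$$
\end{enumerate}

Statement (H), for all $\theta$, completes the proof of Theorem \ref{main}. Statement (N) says that a form of small energy has almost no mass at intermediate scales. In the rest of this section and in the next one, \emph{we assume both statements for all charges of smaller height}.

\subsection{Comparison with products}

We localise by means of the pointwise identity
\begin{equation}\label{ims}
\sum_a\abs{D_f(\chi_au)}^2=\abs{D_fu}^2+\sum_a\abs{\nabla\chi_a}^2\abs u^2,\quad\text{where }\sum_a\chi_a^2=1.
\end{equation}
As $N_\gamma$ is Ricci-flat, volume comparison provides, for each $R$, such a partition subordinate to balls of radius $R$, with $\sum\abs{\nabla\chi_a}^2\leq CR^{-2}$.

Let $U\subset\Omega^\sharp_\lambda$ be an open set on which the periods of $\theta\sigma$ lie in $2\pi\Z$. The map
$$u\mapsto\tilde u=e^{-i\theta\int\sigma}\,\Gamma^*u$$
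commutes with the twisted differentials. We have no rate of convergence for the metrics, and the following lemma makes a rate unnecessary.

\begin{lem}\label{transfer}
Assume that $\abs{\Gamma^*g-g}\leq\epsilon\leq\frac12$ on $U$. Let $u$ and $v$ be forms on $N_\gamma$ and $Y_\lambda$, such that $\tilde u$ or $v$ has compact support in $U$. Then
\begin{equation}\label{weak}
\abs{\langle\widetilde{Du},v\rangle-\langle\tilde u,Dv\rangle}\leq C\epsilon\big(\norm{Du}\,\norm v+\norm u\,\norm{Dv}\big).
\end{equation}
If $\tilde u$ has compact support in $U$, there is a form $u'$ on $Y_\lambda$ such that
$$\norm{u'-\tilde u}\leq C\epsilon\norm u,\qquad\norm{Du'-\widetilde{Du}}\leq C\epsilon\norm{Du}.$$
\end{lem}

\begin{proof}
The identity $\langle\widetilde{du},v\rangle=\langle\tilde u,d^*v\rangle$ holds for the product metric. The identity $\langle\widetilde{d^*u},v\rangle=\langle\tilde u,dv\rangle$ holds for $\Gamma^*g$. Changing the inner product in the second one gives (\ref{weak}). By the Hahn-Banach theorem, the difference in (\ref{weak}) can be written $\langle e_1,Dv\rangle-\langle e_2,v\rangle$, with $\norm{e_1}\leq C\epsilon\norm u$ and $\norm{e_2}\leq C\epsilon\norm{Du}$. We take $u'=\tilde u+e_1$.
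\end{proof}

\begin{lem}\label{chart}
For every $\epsilon>0$ there is $K$ with the following property. Let $R\geq1$ and $\rho(m)\geq KR$. After a rotation, the ball $B(m,2R)$ lies in $\Gamma(U)$, for a decomposition $\lambda$ with $s\geq2$ and an open set $U\subset\Omega_\lambda^\sharp$ on which:
\begin{itemize}
\item $\Gamma$ is injective, $\sigma$ is exact and $\abs{\Gamma^*g-g}\leq\epsilon$;
\item the cores of the factors are at distances larger than $R/\epsilon$;
\item $\Gamma^*d\rho$ is $\epsilon$-close to a constant unit $1$-form on $W_\lambda$.
\end{itemize}
\end{lem}

\begin{proof}
Take a sequence with $\rho(m_n)/R_n\to\infty$. The sets $Z(m_n)/\rho(m_n)$ subconverge to a set of $s\geq2$ points. Rotate so that no two of them lie on a vertical line. By Theorem \ref{glue}(3), $m_n=\Gamma(y_n)$ with $\rho(y_{n,j})=o(\rho(m_n))$. Choose $R_n'$ with $R_n+\sum\rho(y_{n,j})\ll R_n'\ll\rho(m_n)$. Let $U$ be the product of the ball of radius $R_n'$ about the centres of $y_n$ with the sets $\{\rho<R_n'\}\subset N_{\gamma_j}$. Its image contains $B(m_n,2R_n)$, by lifting paths. The other properties follow from Theorem \ref{glue} and Lemmas \ref{radius} and \ref{periods}.
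\end{proof}

The induction hypothesis now gives (N) at infinity.

\begin{lem}\label{outer}
For every $\epsilon>0$ there are $K$, $L$ and $C$ such that, for all $R\geq1$,
$$\norm u_{A(L,R)\cap\{\rho\geq KR\}}\leq\epsilon\norm u+CR\norm{Du}.$$
\end{lem}

\begin{proof}
Let $L_1$ and $C_1$ be the constants given by (N) for $\epsilon$ and the smaller charges. On $Y_\lambda$, the quantity $\norm{Du}^2$ is the sum of the corresponding quantities for the factors. So the inequality (N) for one factor also holds on $Y_\lambda$.

Use (\ref{ims}) with balls of radius $K_1R$. If $K$ is large enough, depending on $K_1$, then Lemma \ref{chart} applies to each ball which meets $\{\rho\geq KR\}$. In its chart, $\Gamma(y)\in A(L_1+C,R)$ implies $y_j\in A(L_1,CR)$ for some $j$. Put $L=L_1+C$, and apply (N) to the form $(\chi_au)'$ of Lemma \ref{transfer}. This gives
$$\norm{\chi_au}_{A(L,R)}\leq C\epsilon\norm{\chi_au}+CC_1R\norm{D(\chi_au)},$$
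where $C$ does not depend on $\epsilon$ or $K_1$. We sum the squares, and choose $K_1\geq C_1/\epsilon$.
\end{proof}

\subsection{The limit model}

The $L^2$ kernel of $D$ on $N_\lambda$ is $\cH_\lambda=\bigotimes\cH_{\gamma_j}$. Define
$$\cF=\bigoplus_\lambda L^2\big(W_\lambda;\Lambda^*W_\lambda^*\otimes\cH_\lambda\big)^{\fS_\lambda},$$
where the norms are integrals over $W_\lambda/\fS_\lambda$. The sum runs over the unordered decompositions of $\gamma$, including $\lambda=(\gamma)$, whose term is $\cH_\gamma$. We view the elements of $\cF$ as invariant forms on the spaces $Y_\lambda$, and we let $D_0$ be the flat operator $d+d^*$ along $W_\lambda$.

Let $W_\lambda^\circ\subset W_\lambda$ be the set of configurations with distinct horizontal projections. Its complement has codimension two. A \emph{test form} is a smooth element of $\cF$ with compact support in the sets $W_\lambda^\circ$.

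Suppose that $s\geq2$ and $\cH_\lambda\neq0$. By (H), each $(\gamma_j,\theta\gamma_j)$ is of the form $(k\alpha^\vee,\ell\alpha)$. Hence
$$\theta\langle\gamma_j,\gamma_{j'}\rangle\in\Z,\qquad\theta\abs{\gamma_j}^2=2k\ell\in2\Z .$$
By Lemma \ref{periods}, the factor $e^{-i\theta\int\sigma}$ is then defined on the whole of $\Omega_\lambda^\sharp/\fS_\lambda$. So $u\mapsto\tilde u$ identifies forms on $\Gamma(\Omega_\lambda^\sharp)$ with $\fS_\lambda$-invariant forms on $\Omega_\lambda^\sharp$.

Let $R_n\to\infty$. Given a test form $V$, we dilate it by $R_n$ along $W_\lambda$, keeping its components in a constant orthonormal coframe and preserving its norm. If $s\geq2$, we multiply it by $\chi_n=\prod_j\chi(\rho(y_j)/\delta_nR_n)$ and carry it to $N_\gamma$. We call the result $J_nV$. For $\eta\in\cH_\lambda$,
$$R_n\norm{\,\abs{\nabla\chi_n}\,\eta}\leq C\delta_n^{-1}\norm\eta_{\{\max_j\rho(y_j)\geq\delta_nR_n\}}.$$
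We let $\delta_n$ tend to zero so slowly that $\delta_nR_n\to\infty$ and the right-hand side tends to zero.

Up to an arbitrarily small error in $L^2$, the part of $J_nV$ coming from $\lambda$ is supported where the factors have bounded sizes and are at distances of order $R_n$. These regions are disjoint for different $\lambda$. So $\langle J_nV,J_nV'\rangle\to\langle V,V'\rangle$.

For a bounded sequence $u_n$ of forms on $N_\gamma$, we write $u_n\rightharpoonup U\in\cF$ if $\langle u_n,J_nV\rangle\to\langle U,V\rangle$ for all test forms $V$. Such a weak limit exists after extraction, and $\norm U\leq\liminf\norm{u_n}$. The convergence is \emph{strong} if $\norm{u_n}\to\norm U$. Inner products pass to strong limits.

Let $\varphi$ be bounded and continuous, with $\varphi(0)=0$. By Lemma \ref{radius}(3), multiplication by $\varphi(\rho/R_n)$ becomes multiplication by $\varphi(\abs x)$ in the limit. The same holds for the exterior and interior products by $\varphi(\rho/R_n)\,d\rho$.

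\begin{prop}\label{limit}
Assume that $\norm{u_n}+R_n\norm{Du_n}$ is bounded.
\begin{enumerate}
\item If $u_n\rightharpoonup U$, then $U$ is of class $H^1$ and $R_nDu_n\rightharpoonup D_0U$.
\item Assume also that for every $\epsilon>0$ there are $L$ and $\delta>0$ such that
\begin{equation}\label{tight}
\limsup\norm{u_n}_{A(L,\delta R_n)\cup\{\rho\geq R_n/\delta\}}\leq\epsilon .
\end{equation}
Then after extraction, and after applying almost any fixed rotation to the $u_n$, every weakly convergent subsequence converges strongly.
\end{enumerate}
\end{prop}

\begin{proof}
By (\ref{weak}) and the choice of $\delta_n$, we have $\langle R_nDu_n,J_nV\rangle-\langle u_n,J_nD_0V\rangle\to0$. So any weak limit of $R_nDu_n$ equals $D_0U$ on the sets $W_\lambda^\circ$. A subspace of codimension two can be cut off by functions whose gradients tend to zero in $L^2_{loc}$, so the equality holds on $W_\lambda$. This proves (1).

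For (2), push the measures $\abs{u_n}^2$ forward by $m\mapsto Z(m)/R_n$. After extraction they converge, for the Hausdorff topology, to a measure carried by the finite subsets of $\R^3$. By Fubini's theorem, after almost any rotation, almost none of these sets has two points on a vertical line.

Outside $A(L,\delta R_n)$, the core splits into parts of diameter less than $L$, at mutual distances larger than $\delta R_n$. By the previous paragraph, at the cost of another $\epsilon$ we may assume that their horizontal distances exceed $\delta'R_n$, for some $\delta'>0$. So by Theorem \ref{glue}(3), up to an error $2\epsilon+o(1)$, the form $u_n$ is carried by the sets $\Gamma(R_nK\times K')$, with $K\subset W_\lambda^\circ$ and $K'\subset N_\lambda$ compact. It remains to show that on $K\times K'$ the rescaled forms $\tilde u_n$ converge in $L^2$ to the component $U_\lambda$ of the weak limit.

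This is a local question on $W_\lambda^\circ$, and $\sigma$ is exact over a small ball $B$, even if $\cH_\lambda=0$. Cut $\tilde u_n$ off in $R_nB\times\{\max_j\rho(y_j)<\delta''R_n\}$, with $\delta''$ small and fixed. The gradient of the cut-off function is $O(1/R_n)$. So Lemma \ref{transfer} replaces the result, up to $o(1)$ in $L^2$, by forms $u_n'$ on $Y_\lambda$ with $\norm{Du_n'}\leq C/R_n$.

After rescaling $W_\lambda$, the derivatives of $u_n'$ along $W_\lambda$ are bounded in $L^2$, and its image under the operator $D$ of $N_\lambda$ tends to zero. By Rellich's theorem, $u_n'$ subconverges in $L^2_{loc}$. The limit is in $L^2$ and is harmonic along $N_\lambda$, so it takes its values in $\cH_\lambda$. Pairing with test forms identifies it with $U_\lambda$ over a smaller ball. For $\lambda=(\gamma)$, Rellich's theorem applies directly to $u_n$.
\end{proof}

\subsection{The weighted estimate}

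\begin{prop}\label{estimate}
The space $\cH_\gamma$ has finite dimension. If $P$ is the orthogonal projection on it, then
$$\norm{u-Pu}\leq C\norm{\rho Du}$$
for all compactly supported $u$. Moreover, \emph{(N)} holds for $\gamma$.
\end{prop}

\begin{proof}
If $s\geq2$, then $W_\lambda$ has dimension at least three, so Hardy's inequality gives $\norm{V/\abs x}\leq2\norm{D_0V}$. By duality,
\begin{equation}\label{hardy}
\norm U\leq2\norm{\,\abs x\,D_0U}.
\end{equation}

Fix $K_1>1$. We claim that $\norm u\leq3\norm{\rho Du}$ for all $u$ supported in $\{R\leq\rho\leq K_1R\}$, once $R$ is large. Otherwise we get $R_n\to\infty$ and such forms $u_n$, with $\norm{u_n}=1$ and $\norm{\rho Du_n}\leq\frac13$. Lemma \ref{outer}, used with $R=\delta R_n$, gives (\ref{tight}). So after a rotation there is a strong limit $U$. It has no component on $\cH_\gamma$, and it satisfies $\norm U=1$ and $\norm{\,\abs x\,D_0U}\leq\frac13$. This contradicts (\ref{hardy}).

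There is a partition subordinate to these shells with $\sum\abs{\nabla\chi_a}^2\leq C(\rho\log K_1)^{-2}$. For $K_1$ large, (\ref{ims}) then gives
$$\norm u\leq C\norm{\rho Du}+C\norm u_{\{\rho\leq C\}}.$$
By cutting off, this extends to all $u\in L^2$ with $\rho Du\in L^2$. The first two assertions follow from Rellich's theorem.

To prove (N), let $K$ be given by Lemma \ref{outer}. It remains to treat $\{\rho\leq KR\}$. Choose a logarithmic cut-off function $\chi$, equal to $1$ on this set and supported in $\{\rho\leq K'R\}$, with $\abs{\nabla\chi}\leq\epsilon/\rho$. Then
$$\norm{\chi u-P(\chi u)}\leq C\epsilon\norm u+CK'R\norm{Du}.$$
Since $\cH_\gamma$ has finite dimension and $\rho\geq L/C$ on $A(L,R)$, we have $\norm{P(\chi u)}_{A(L,R)}\leq\epsilon\norm u$ for $L$ large.
\end{proof}

\section{Harmonic forms and the Euler characteristic}

It remains to prove (H) for $\gamma$. For large $R$, we use
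$$f=\sqrt{1+\rho^2/R^2}\ \text{ on }N_\gamma,\qquad f_0=\sqrt{1+\abs x^2}\ \text{ on }W_\lambda .$$
Note that $D_f-D$ is an operator of order zero and of size $O(1/R)$. We write $H^*(N_\gamma)$ for the cohomology of the twisted differential on all smooth forms.

\begin{lem}\label{witten}
There are $K$ and $C$, independent of $R\geq1$, such that
\begin{equation}\label{far}
\norm u\leq CR\norm{D_fu}\quad\text{if $u$ is supported in }\{\rho\geq KR\}.
\end{equation}
The operator $D_f$ is Fredholm, and its kernel is isomorphic to $H^*(N_\gamma)$ in each degree.
\end{lem}

\begin{proof}
If $l$ is a linear function of norm one on $W_\lambda$, then $D_{l/R}^2=D^2+R^{-2}$ on $Y_\lambda$. Let $u$ be supported in a ball of radius $K_1R$ which meets $\{\rho\geq KR\}$. For $K$ large, Lemma \ref{chart} applies to this ball, and $R\,\nabla f$ is $C\epsilon$-close to the gradient of such a function $l$. Applying $\norm{u'}\leq R\norm{D_{l/R}u'}$ to the form of Lemma \ref{transfer}, we get
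$$\norm u\leq CR\norm{D_fu}+C\epsilon\norm u,$$
with $C$ independent of $K_1$. We take $\epsilon$ small and $K_1$ large, and (\ref{far}) follows from (\ref{ims}). It implies that $D_f$ is Fredholm.

Multiplication by $e^f$ identifies $d_f$ with $d$ acting on $L^2(e^{-2f})$. By Lemma \ref{radius}(2), for $\rho_1$ large, the flow of $\nabla\rho/\abs{\nabla\rho}^2$ on $\{\rho\geq\rho_1\}$ distorts the metric by at most $e^{\epsilon\tau}$ in time $\tau$, with $\epsilon\ll1/R$. Let $\pi:N_\gamma\to\{\rho\leq\rho_1+1\}$ be a smooth map which pushes the end back along this flow. Integration along the flow lines gives a homotopy formula $1-\pi^*=dH+Hd$. The weight $e^{-f}$ decays faster than the distortion grows. So $H$ preserves the smooth forms in $L^2(e^{-2f})$, and $\pi^*$ sends every smooth form into this space.

Hence every class in $H^*(N_\gamma)$ has a representative in $L^2(e^{-2f})$. If a smooth form $\beta$ in this space equals $dv$, then it has the primitive $\pi^*v+H\beta$ in the same space. We conclude by the Hodge decomposition.
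\end{proof}

Let $D_{0,f}$ be the deformation of $D_0$ by $f_0$. For $\beta=e^{f_0}U$, the Bochner formula reads
$$\norm{D_{0,f}U}^2=\int\big(\abs{\nabla\beta}^2+2\langle\nabla^2f_0\cdot\beta,\beta\rangle\big)e^{-2f_0},$$
where $\nabla$ is the derivative along $W_\lambda$ and the Hessian acts as a derivation on $\Lambda^*W_\lambda^*$. Since $f_0$ is strictly convex, $U$ is in the kernel exactly when $\beta$ is constant and has degree zero along $W_\lambda$. So, as a graded space,
\begin{equation}\label{fock}
\ker D_{0,f}=\bigoplus_\lambda\cH_\lambda^{\fS_\lambda}.
\end{equation}

\begin{prop}\label{small}
For $\epsilon$ small enough and then $R$ large enough, the spectral subspace $\cE$ of $R^2D_f^2$ for the interval $[0,\epsilon]$ has the same dimension as \emph{(\ref{fock})} in each degree.
\end{prop}

\begin{proof}
Let $R_n\to\infty$, and suppose that $\norm{u_n}=1$ and $R_n\norm{D_fu_n}\to0$. Then $R_n\norm{Du_n}$ is bounded. Applying (\ref{far}) to $u_n$ cut off at the scale $R_n/\delta$, we get $\norm{u_n}_{\{\rho\geq R_n/\delta\}}\leq C\delta+o(1)$. Together with (N), this gives (\ref{tight}). By Proposition \ref{limit}, finitely many orthonormal sequences of this kind converge, after extraction and a common rotation, to orthonormal elements of $\ker D_{0,f}$. This bounds $\dim\cE$ from above in each degree.

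Conversely, let $V\in\ker D_{0,f}$. Approximating $V$ by test forms, we find $v_n$ which converge strongly to $V$. Put $u_n=(R_nD_f-i)^{-1}v_n$, so that
$$\norm{u_n}^2+R_n^2\norm{D_fu_n}^2=\norm{v_n}^2\to\norm V^2 .$$
By Proposition \ref{limit}(1), a weak limit $U$ of $u_n$ solves $(D_{0,f}-i)U=V$, so $U=iV$. The identity above then forces strong convergence and $R_n\norm{D_fu_n}\to0$. Since $D_f^2$ preserves the degree, the min-max principle gives the lower bound in each degree.
\end{proof}

By (\ref{weights}), we may now assume that $\theta\gamma\in Q$. All our graded spaces contain the exterior algebra $\Lambda(\kappa)$ as a factor, so their Euler characteristics vanish. For a graded space with Poincar\'e polynomial $(1+t)P(t)$, we therefore put $\chi'=P(-1)$. We write $\chi'(N_\gamma)$ for $\chi'(H^*(N_\gamma))$.

\begin{thm}\label{euler}
If $\theta\gamma\in Q$, then
$$\chi'(N_\gamma)=\sum_sh(\gamma/s),$$
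where $s$ runs over the positive integers dividing $\gamma$.
\end{thm}

\begin{proof}
For $R$ large, (\ref{weights}) shows that all the elements of $\cE$ have weight $\theta\gamma$. So $\iota_{X_\mu}$ anticommutes with $d_f$ on $\cE$. The operators $\iota_{X_\mu}$ and $\kappa\wedge$ commute with $D_f^2$, because $X_\mu$ is parallel and preserves $f$. Thus $\cE=\cE'\otimes\Lambda(\kappa)$ as a complex, where $\cE'=\cE\cap\ker\iota_{X_\mu}$. The complex $\cE'$ has the same Euler characteristic as its cohomology. So Lemma \ref{witten} and Proposition \ref{small} give
$$\chi'(N_\gamma)=\chi'(\cE)=\sum_\lambda\chi'\big(\cH_\lambda^{\fS_\lambda}\big).$$

By (\ref{split}) and Lemma \ref{middle}, the term $\lambda=(\gamma)$ equals $h(\gamma)$. For a smaller charge $\beta$, the space $\cH_\beta$ is either zero or spanned by an even form $\eta$ and the odd form $\kappa\wedge\eta$. Its graded symmetric power of order $j\geq1$ therefore has Poincar\'e polynomial
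$$h(\beta)\,t^{j(2\hgt\beta-2)}(1+t).$$
The space $\cH_\lambda^{\fS_\lambda}$ is a tensor product of such powers, one for each distinct charge in $\lambda$. If $\lambda$ contains two distinct charges, then $(1+t)^2$ divides the Poincar\'e polynomial and the term vanishes. If $\lambda$ consists of $s$ copies of $\gamma/s$, the term equals $h(\gamma/s)$.
\end{proof}

The left-hand side is computed by the torus action, and this is where the roots appear.

\begin{lem}\label{fixed}
Let $\theta\gamma\in Q$. Then $\chi'(N_\gamma)=1$ if $\gamma$ is a multiple of a coroot, and $\chi'(N_\gamma)=0$ otherwise.
\end{lem}

\begin{proof}
On any $T$-invariant open set, $\chi'$ is the Euler characteristic of the complex of forms of weight $\theta\gamma$ killed by $\iota_{X_\mu}$. So it is additive in invariant Mayer-Vietoris sequences. It vanishes on a tubular neighbourhood of an orbit of dimension $j\geq2$, whose Poincar\'e polynomial is $0$ or $(1+t)^j$.

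Let $T'\subset T$ be the subtorus with Lie algebra $\gamma^\perp$. By (\ref{kappa}), every orbit has dimension at least one, with equality exactly on the fixed set of $T'$. By Lemma \ref{radius}, $N_\gamma$ retracts equivariantly on a compact manifold with boundary. This manifold is obtained from its fixed set by attaching finitely many equivariant cells, whose orbits have dimension at least two. Hence $\chi'(N_\gamma)=\chi'(N_\gamma^{T'})$.

A framed monopole is fixed by $T'$ exactly when it reduces to the centraliser of $T'$. If $\gamma$ is not proportional to a root, this centraliser is $T$. There is no non-trivial smooth abelian monopole, so the fixed set is empty.

If $\gamma=k\alpha^\vee$, then $T'=\ker\alpha$, and the centraliser has Lie algebra $\mathfrak{su}(2)\oplus\gamma^\perp$. The fixed set is then the space of centred framed $SU(2)$ monopoles of charge $k$, on which the circle $T/T'$ acts freely. Our complex is the de Rham complex of the quotient with values in a flat line bundle, so $\chi'$ is the Euler characteristic of the quotient. By Donaldson's theorem \cite{Don}, this quotient is the space of rational functions of degree $k$ which vanish at infinity and whose poles have sum zero, taken modulo scalars. The rotations of the variable have the single fixed point $z^{-k}$. So the Euler characteristic is $1$.
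\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Statement (N) for $\gamma$ was proved in Proposition \ref{estimate}. Statement (H) holds by (\ref{split}) if $\theta\gamma\notin Q$, so let $\theta\gamma\in Q$. If $\gamma$ is not a multiple of a coroot, Theorem \ref{euler} and Lemma \ref{fixed} give $h(\gamma)=0$. Otherwise $(\gamma,\theta\gamma)=(k\alpha^\vee,\ell\alpha)$ with $\ell\in\Z$, and
$$h(\gamma)=1-\sum_{s\geq2}h(\gamma/s).$$
By the induction hypothesis, the term $h(\gamma/s)$ equals $1$ if $s=\gcd(k,\ell)$, and $0$ otherwise. So $h(\gamma)=1$ if $k$ and $\ell$ are coprime, and $h(\gamma)=0$ if they are not. This completes the induction. The degree is given by Lemma \ref{middle}.
\end{proof}

The two gravitational instantons illustrate the count, with $\theta=0$. Both have $\chi'=1$. The end of Taub-NUT describes two monopoles of different charges. It contributes $0$, which leaves one harmonic form. The end of the Atiyah-Hitchin manifold describes two monopoles of the same charge. It contributes $1$, which leaves none.

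\appendix

\section{Uniform estimates in weighted norms}

\subsection{The decay of monopoles}

Where $\Phi$ is close to $\cO$, we write $c=b+w$ as in \S\ref{sec:moduli}, and we split sections as $a=a^{\ft}+a^\perp$. Since $[w,\Phi]=(d_c\Phi)^\perp$ and $\mu$ is regular, $\abs w\leq C\abs{F^\perp}$. We have $\cD_c=\cD_b+O(\abs w)$. The operator $\cD_b$ preserves the splitting, and on $\ft$ it is the flat operator $d^*\oplus d^+$.

On $\ft^\perp$, the operator $\cD_{\mu\,dx_0}$ has constant coefficients, and its fundamental solution is integrable and decays exponentially. We compare $\cD_b$ with it in a radial gauge on the ball $B=B(p,L_0)$. Taking $L_0$ large and then $\epsilon_0$ small, we get
\begin{equation}\label{massive}
\abs{a^\perp(p)}\leq\tfrac14\sup_B\abs{a^\perp}+C\sup_B\abs{\cD_ba^\perp}
\end{equation}
whenever $\abs F\leq\epsilon_0$ and $\dist(\Phi,\cO)\leq\epsilon_0$ on $B$.

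\begin{lem}\label{decay}
For non-trivial monopoles of bounded energy, the core is non-empty and is covered by a bounded number of unit balls. The estimates \emph{(\ref{bounds})} and \emph{(\ref{lip})} hold. If the core lies in $B(0,R)$ with $R\geq1$, then
\begin{equation}\label{multipole}
d_c\Phi=\frac{\gamma\,d\abs p}{2\abs p^2}+O(R\abs p^{-3})\quad\text{for }\abs p\geq2R.
\end{equation}
\end{lem}

\begin{proof}
The maximum principle gives $\abs\Phi\leq\abs\mu$. The energy of $c$ in a ball of radius $\delta$ in $\R^4$ is $O(\delta)$. So Uhlenbeck's regularity theorem for instantons of small energy gives $\abs{\nabla^lF(p)}\leq C_l\norm F_{L^2(B(p,1))}$. For each $\epsilon>0$, the set $\{\abs F\geq\epsilon\}$ is therefore covered by a bounded number of unit balls.

For a smooth invariant function $P$ on $\fg$, the equation $d_c^*d_c\Phi=0$ gives
\begin{equation}\label{hess}
\Delta P(\Phi)=-\nabla^2P(d_c\Phi,d_c\Phi).
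\end{equation}
If $\abs F\leq\epsilon$ on $B(p,L)$, Green's formula yields $\abs{P(\Phi(p))-P(\mu)}\leq C(\epsilon^2L^2+L^{-1})$. Finitely many invariant polynomials separate the orbits, so the core is covered by a bounded number of unit balls.

Apply (\ref{massive}) to the zero mode $d_c\Phi$. The last term is at most $C\sup_B\abs w\abs F\leq C\epsilon_0\sup_B\abs{F^\perp}$. So for $\epsilon_0$ small, $\abs{F^\perp(p)}\leq\frac12\sup_B\abs{F^\perp}$ when $B$ misses the core. Iterating, we get $\abs{F^\perp}+\abs w\leq Ce^{-\nu r}$. If the core were empty, the monopole would be abelian, hence trivial.

Now take $P$ with values in $\ft$, equal near $\cO$ to the conjugate which is close to $\mu$. Its Hessian vanishes on $\ft$ near $\mu$, so (\ref{hess}) is $O(e^{-\nu r})$. Green's formula gives $\abs{P(\Phi)-\mu}\leq Cr^{-1}$ and $\abs{dP(\Phi)}\leq Cr^{-2}$, as well as (\ref{multipole}). This proves the bounds on $\Phi$ and $F$.

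A zero mode $\psi$ of norm one is bounded, by local elliptic estimates. So $\cD_b\psi=O(e^{-\nu r})$, and (\ref{massive}) shows that $\psi^\perp$ decays exponentially. After a cut-off near the core, $\psi^{\ft}$ is an $L^2$ solution of the flat equation with a right-hand side in $O(e^{-\nu r})$. Hence it is $O(r^{-2})$.

Finally, $\abs F$ and $\dist(\Phi,\cO)$ are at most $\epsilon_0/2$ at a fixed distance from $Z(m)$, and they vary at bounded speed along unit speed curves in $M_\gamma$. So the core moves by a bounded amount in a fixed short time, which gives (\ref{lip}).
\end{proof}

\subsection{The right inverse}

Let $Z$ be a non-empty set covered by a bounded number of unit balls, and put $r=1+\dist(\cdot,Z)$. Let $c$ be any configuration satisfying
$$\abs{F_c}\leq Cr^{-2},\qquad\abs{\nabla F_c}\leq C,\qquad\dist(\Phi,\cO)\leq Cr^{-1}.$$
With the usual normalisation of $\Lambda^+$, the Weitzenb\"ock formula is $\cD_c\cD_c^*u=\nabla_c^*\nabla_cu+F_c^+\cdot u$. We define $G_cf=\cD_c^*u$, where $u$ is the decaying solution of $\nabla_c^*\nabla_cu=f$. When $c$ is a monopole, $G_c$ is a right inverse of $\cD_c$ with range orthogonal to the zero modes.

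\begin{lem}\label{inverse}
The following statements hold with uniform constants.
\begin{enumerate}
\item We have $\norm{G_cf}_*\leq C\norm f_{**}$.
\item If $\norm{F_c^+}_{**}$ is small, there is a monopole $c+a$ with $\norm a_*\leq C\norm{F_c^+}_{**}$.
\item If $c$ and $c+a$ are monopoles and $\norm a_*$ is small, their distance in the moduli space is at most $C\norm a_*$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\norm f_{**}=1$ and $a=G_cf$. Kato's inequality bounds $\abs u$ by the Newtonian potential of $\abs f$, so $\abs u\leq Cr^{-3/4}$. Local elliptic estimates give $\abs a\leq Cr^{-3/4}$. Since $\abs w+\abs{F_c^+}\leq Cr^{-2}$, we get $\abs{\cD_ba}\leq Cr^{-11/4}$ where $r$ is large. By (\ref{massive}), $\abs{a^\perp}\leq Cr^{-11/4}$. Caccioppoli's inequality for $u$ bounds the quadratic mean of $a$ on $B(p,r/2)$ by $Cr^{-7/4}$. The interior estimate for the flat operator on this ball then gives $\abs{a^{\ft}}\leq Cr^{-7/4}$. This proves (1).

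Put $B(a)=\frac12[a\wedge a]^+$, so that $\norm{B(a)}_{**}\leq C\norm a_*^2$. For (2), we take $a=G_cf$ and solve
$$f+F_c^+\cdot u+B(G_cf)+F_c^+=0$$
by the contraction principle. Elliptic regularity shows that $c+a$ is smooth and has finite energy.

In (3) we have $d_c^+a=-B(a)$. So $c+\tau a+G_cf_\tau$ is a monopole if
$$f_\tau=\tau B(a)-B(\tau a+G_cf_\tau).$$
For $\tau\in[0,1]$, this equation has a unique small solution. It is smooth in $\tau$, it vanishes at both ends, and $\norm{\partial_\tau f_\tau}_{**}\leq C\norm a_*^2$. This gives a path of length at most $C\norm a_*$.
\end{proof}

\end{document}
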